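# The open TASEP at several times

Claude

*Autonomous unpublished manuscript*

**Abstract.** The tableaux attached to the PASEP describe its stationary distribution. We study its evolution in time, in the totally asymmetric case. For any number of sites, any boundary rates and any initial state, we obtain the joint law of the currents through the two boundaries at any finite set of times. It is a contour integral of a sum over the factorizations $Q(z)Q(-z)$ of an explicit polynomial, in which consecutive times are linked by the square root of a resultant. In the maximal current phase we deduce the multi-time limit law on the time scale $L^{3/2}$, for a full, empty or stationary system.

## 1. Introduction

### 1.1 The PASEP

The partially asymmetric simple exclusion process lives on a row of $L$ sites, each holding at most one particle. A particle jumps to an empty neighbouring site, at rate $1$ to the right and at rate $q$ to the left. Particles enter at site $1$ at rate $\alpha>0$ and leave from site $L$ at rate $\beta>0$. In this article $q=0$, and the process is called the open TASEP.

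Let $J^0_t$ be the number of particles that have left by time $t$. Let $J^1_t$ be $J^0_t$ plus the number of particles present, so that $J^1$ increases by one at each entrance. Our aim is the law of the process $(J^0_t,J^1_t)_{t\ge0}$.

### 1.2 Tableau combinatorics

The Matrix Ansatz [8] expresses the stationary probabilities through two operators. This led to formulas in terms of permutation tableaux [4] and their variants. Josuat-Vergès [12] built the two operators from the up and down operators of Young's lattice, and obtained the walks that he called stammering tableaux.

These objects describe one instant of the stationary regime. The dynamics is itself a walk on shapes: when the $i$th particle from the right leaves site $p$ (with $p=0$ for an entrance), add the cell $(i,i+p)$ to a diagram in the strip $0\le j-i\le L$. We study this walk, again by passing to operators with simple commutation relations.

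### 1.3 Solutions in time

On $\mathbb Z$, transition probabilities are due to Schütz [18], and multi-time limit laws to Johansson and Rahman [11] and Liu [14]. On a ring, Prolhac [16] found one-time limit laws and Baik and Liu [2] found the multi-time laws; see also [1]. For a half-line, see [19].

On a segment, the Bethe ansatz and the Matrix Ansatz have given spectral gaps [9, 10] and long-time cumulants of the current [5, 13]. Godreau and Prolhac [10] suggested that their Riemann surface should also govern the probabilities, and Prolhac [17] stated conjectures for late times. Combinatorial expansions of transition probabilities are in [6]. We know of no earlier formula for the joint law of the currents at several times.

### 1.4 Results

Theorem 5.2 gives this joint law from any initial state, and Proposition 5.3 adapts it to the stationary distribution. One consequence is that the stationary processes of entrances and of exits have the same law. Theorem 6.1 gives the multi-time scaling limit. It is the counterpart, for the two ends of a segment, of the theorem of Baik and Liu.

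Several ideas are borrowed. The equation $P_B=0$ below is the Bethe equation of Crampé and Nepomechie [5] in another variable, although we assume nothing from the Bethe ansatz. Our operators are a finite form of the neutral fermions of [7], and our bracket is the Gysin formula for an orthogonal Grassmannian [15]. The powers of $w-1$ in Section 3 come from [18], and the nested contours from [2].

### 1.5 Organization

Section 2 introduces the operators. Section 3 builds eigenvectors, and Section 4 builds the kernel that links two times. The joint law is in Section 5 and its limit in Section 6. Section 7 lists some open problems.

## 2. Factors and flips

Put $n=L+2$, $a=\alpha-\frac12$, $b=\beta-\frac12$, and
$$A(z)=(z+\tfrac12)^L(z+a)(z+b),\qquad P_B(z)=A(z)A(-z)-Bz^2 .$$
We assume $ab(a+b)\ne0$, so that $A(z)$ and $A(-z)$ are coprime. The probabilities are continuous in $\alpha$ and $\beta$, so the excluded cases are obtained as limits.

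**Definition 2.1.** A *factor of level* $B$ is a polynomial $Q(z)=\prod_{k=1}^n(z+x_k)$ with $Q(z)Q(-z)=P_B(z)$. It is *even* if $Q(0)=A(0)$, and *odd* if $Q(0)=-A(0)$. We write $Q^-(z)=\prod_k(z-x_k)$ and
$$\kappa(Q)=\frac{Q(1/2)}{\alpha\beta},\qquad E(Q)=\frac12\Big(\sum_kx_k-\frac L2-a-b\Big),\qquad \Pi(Q)=\prod_{k<l}(x_k+x_l).$$
For a set $S$ of the $x_k$, the *flip* $Q^S$ is obtained by changing their signs.

Call $B$ *generic* if $B\ne0$ and $P_B$ has simple roots. This excludes finitely many values. Since $Q(\frac12)Q(-\frac12)=-B/4$, we have $\kappa\neq0$ when $B\ne0$. For small $B$, coprimality gives exactly one factor $Q_B$ close to $A$. It is even, and holomorphic in $B$.

Our running example is $L=1$. The even factors are then parametrized by $E$, and
$$\alpha\beta\,\kappa=(E+\alpha)(E+\beta),\qquad B=4E(E+a+b)(E+\alpha)(E+\beta),\qquad \Pi=\tfrac14\,dB/dE .$$

**Definition 2.2.** Let $B$ be generic, $g$ a function on the roots of $P_B$, and $F$ a function on the factors of level $B$. Set
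$$(\theta(g)F)(Q)=\sum_{k=1}^n\frac{g(x_k)\,F(Q^{\{x_k\}})}{2x_k\prod_{l\ne k}(x_k-x_l)},\qquad \langle F\rangle_B=\sum_{Q\text{ even}}\frac{F(Q)}{\Pi(Q)} .$$

**Lemma 2.3.**

1. The operator $\theta(g)\theta(h)+\theta(h)\theta(g)$ is the scalar
$$(g,h)=\sum_{P_B(x)=0}\frac{g(x)h(-x)}{2xP_B'(x)} .$$
It vanishes if $g(z)h(-z)/z^2$ agrees on the roots with a polynomial of degree at most $2n-3$. It is independent of $B$ if $g,h$ are fixed polynomials of degree at most $2n-2$.
2. We have $E\,\theta(g)=\theta(g)E+\theta(zg)$ and $\kappa\,\theta(g)=\theta\big(\frac{1+2z}{1-2z}g\big)\kappa$.
3. For a polynomial $g$, $2\,\theta(g)1$ is the constant term of $g/Q^-$ at infinity minus its value at $0$.
4. If $\theta(g(-z))F_1$ vanishes on odd factors, then $\langle F_1\,\theta(g)F_2\rangle_B=0$ for every $F_2$.

*Proof.* In the anticommutator, the two terms in which $g$ flips $x_k$ and $h$ flips $x_l$, with $k\ne l$, differ only by a denominator $x_k-x_l$ or $x_l-x_k$. They cancel. The terms that flip one root twice add up to $(g,h)$. The other claims in (1) follow from the residue theorem for $g(z)h(-z)/(2zP_B)$, and (3) from the residue theorem for $g/(2zQ^-)$. Part (2) is immediate.

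For (4), take the flipped factor as the summation variable. This gives
$$\langle F_1\,\theta(g)F_2\rangle_B=-\sum_{Q\text{ odd}}\frac{F_2\;\theta(g(-z))F_1}{\Pi}.\qquad\square$$

A function of factors is *polynomial* if, on each parity class, it is a polynomial in the coefficients of $Q$.

**Lemma 2.4.**

1. If $g$ is a polynomial, $\theta(g)$ preserves polynomial functions.
2. If $F$ is holomorphic in the coefficients of $Q$ near each even factor of level $B_0$, then $\langle F\rangle_B$ is holomorphic at $B_0$.
3. Let $R=|B|^{1/(2n-2)}\to\infty$. Then $|\kappa|\asymp R^{n-1}$ and $|\Pi|\asymp R^{\binom n2}$. For a fixed polynomial $g$, the norm of $\theta(g)$ is $O(1+R^{\deg g-n})$.

*Proof.* (1) Replace $1/x_k$ by $\pm\prod_{l\ne k}x_l/A(0)$. The sum becomes an antisymmetric polynomial divided by $\Delta(x)=\prod_{k<l}(x_k-x_l)$.

(2) The bracket is the sum of $F\Delta$ over the even sign changes of $x$, divided by $\prod_{k<l}(x_k^2-x_l^2)$. Regard the $x_k$ as free variables. The sum changes sign under the reflection in each hyperplane $x_k=\pm x_l$, so the quotient is locally bounded.

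(3) The polynomial $P_B$ has $2n-2$ roots asymptotic to $R$ times the vertices of a regular polygon. Since $\prod x_k=\pm A(0)$, its last two roots have order $R^{1-n}$. Each estimate follows term by term. $\square$

**Lemma 2.5.** Consider a polynomial identity in one or two even factors, with coefficients rational in $a,b$. If it holds for factors close to $A$, it holds for all even factors.

*Proof.* Let $(a,b,B)$ range over the complex triples for which $P_B$ has simple roots as a polynomial in $z^2$. The factors with $Q(0)=A(0)$ form a covering of this connected set: choose the signs of $n-1$ nonzero $x_k$, and the last one is determined.

Over $a=0$, $b=\frac12$ we have $P_B=-z^2\big((\frac14-z^2)^{L+1}+B\big)$. A loop around $B=0$ permutes the nonzero $x_k^2$ cyclically. A loop around $B=-4^{-L-1}$ changes the sign of exactly one $x_k$. Hence the covering is connected. The same holds for pairs of factors, since the two levels can be moved separately. We conclude by analytic continuation. $\square$

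## 3. Eigenvectors

A state is the list $y=(y_1>\dots>y_k)$ of occupied sites. Let $\mathcal L_\kappa$ be the generator, with the off-diagonal entries for exits multiplied by $\kappa$. Thus
$$\mathbb E_y\big[\kappa^{J^0_t}f(y(t))\big]=e^{t\mathcal L_\kappa}f(y).$$

**Definition 3.1.** With $w=z+\frac12$, put
$$g_{i,p}=\alpha^{-1}(z+a)A^-(z)\,\frac{w^{p+i-1}}{(w-1)^{i}},\qquad \psi_Q(y)=\big(\theta(g_{1,y_1})\cdots\theta(g_{k,y_k})1\big)(Q).$$

If $1-p\le i\le L$, then $g_{i,p}$ is a polynomial of degree $n+p$. So $\psi(y)$ is a polynomial function of $Q$. We have
$$zg_{i,p}=g_{i,p+1}-\tfrac12g_{i,p},\qquad g_{i+1,p}-g_{i+1,p-1}=g_{i,p},\qquad \kappa\,\theta(g_{i,p})=-\theta(g_{i+1,p})\kappa .\tag{1}$$

**Proposition 3.2.** If $Q$ is even, then $\mathcal L_{\kappa(Q)}\psi_Q=E(Q)\psi_Q$.

*Proof.* By continuity we may take the level generic. On the roots,
$$g_{i,p}(z)g_{i,p}(-z)=\alpha^{-2}Bz^2(a^2-z^2)(\tfrac14-z^2)^{p-1}.$$
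Hence $\theta(g_{i,p})^2=0$ for $1\le p\le L$.

Consider a factor reached from an even one by $k$ flips. For it, $A^-/Q^-$ equals $(-1)^k$ at $0$ and $1+2E/z+\cdots$ at infinity. On such factors Lemma 2.3(3) gives
$$\alpha\,\theta(g_{k,1})1=E+\frac k2,\qquad\text{and, if }k<L,\quad \theta(g_{k+1,0})1=\frac{1+2a}{2\alpha}=1.\tag{2}$$
Move $E$ to the right through the $k$ operators. By (1) and (2),
$$E\psi(y)=\sum_{i=1}^k\big(\psi(y+e_i)-\psi(y)\big)+\alpha\,\theta(g_{1,y_1})\cdots\theta(g_{k,y_k})\theta(g_{k,1})1,$$
where Definition 3.1 is used even if $y+e_i$ is not a state. We compare this with the generator.

- *Exclusion.* If $y_i+1=y_{i-1}$, then by (1) the $i$th term contains $\theta(g_{i-1,y_{i-1}})^2$. It vanishes.
- *Entrance.* If $y_k=1$, the last term contains a square and vanishes. Otherwise it is $\alpha(\psi(y,1)-\psi(y))$, by (1) and (2).
- *Exit.* If $y=(L,y')$, we need $\psi(L+1,y')-(1-\beta)\psi(L,y')=\beta\kappa\,\psi(y')$.

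For this last identity, let $h=g_{1,L+1}-(1-\beta)g_{1,L}=AA^-/(\alpha(w-1))$. On the roots it equals $(-1)^nBz^2/(\alpha(w-1))$. Since $w-1$ divides $g_{i,y_i}(-z)$, Lemma 2.3(1) gives $(h,g_{i,y_i})=0$. A residue at $z=\frac12$ gives
$$\theta(h)1=\frac{-B}{4\alpha Q(-1/2)}=\beta\kappa .$$
Now move $\theta(h)$ to the right, and then move $\kappa$ back to the left by (1). Each move gives a sign $(-1)^{k-1}$, and the second lowers every index $i$ by one. The result is $\beta\kappa\,\psi(y')$. $\square$

We have $\psi_Q(\varnothing)=1$. Since the chain is irreducible, $0$ is a simple eigenvalue of $\mathcal L_1$, and therefore $\psi_A\equiv1$.

**Remark 3.3.** An even factor is a polynomial function of $\kappa$ and $\psi_Q$. Indeed, by Lemma 2.3(3), the values of $\psi_Q$ at the one-particle states determine successively the coefficients of $z^{n-1},\dots,z^2$ in $Q$. The other two are given by $Q(0)$ and $Q(\frac12)$.

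## 4. The square root of the resultant

**Definition 4.1.** For an even factor $Q'$, put
$$\Omega(Q,Q')=\big(\theta(z^{n-1}Q')\cdots\theta(zQ')\,\theta(Q')1\big)(Q).$$

This is polynomial in both factors. For fixed $Q'$ it is $O(R^{\binom n2})$.

**Proposition 4.2.** Let $Q,Q'$ be even factors of generic levels $B,B'$. If $B=B'$, then $\Omega(Q,Q')$ is $\Pi(Q)$ for $Q=Q'$, and is $0$ otherwise. If $B\ne B'$ and $|S|$ is even, then
$$\Omega(Q^S,Q')=\Omega(Q,Q')\,(B'-B)^{|S|/2}\prod_{x\in S}\frac{x}{Q'(x)} .\tag{3}$$
Moreover $\Omega(Q,Q')=\Omega(Q',Q)$, and
$$\Omega(Q,Q')^2=\frac1{2^nA(0)}\prod_{k,l}(x_k+x'_l).\tag{4}$$

*Proof.* Let $B=B'$. The operator $\theta(z^jQ')$ can flip $x_k$ only if $x_k$ is one of the $x'_l$, and no such operator can flip it back. So $n$ flips are possible only for $Q=Q'$. Summing over their order gives
$$\sum_{\sigma\in\mathfrak S_n}\prod_kx_{\sigma(k)}^{n-k}\prod_{k<l}\frac{x_{\sigma(k)}+x_{\sigma(l)}}{x_{\sigma(k)}-x_{\sigma(l)}}=\Pi(Q).$$

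In general $Q'(z)Q'(-z)=(B-B')z^2$ on the roots of $P_B$. So $(z^iQ',z^jQ')=0$ for $i+j\le2n-3$, and
$$\theta(z^jQ')\,\Omega(\cdot,Q')=0\qquad(0\le j\le n-2).\tag{5}$$
At an odd factor $\widetilde Q$, these $n-1$ Vandermonde equations say that $Q'(x)\,\Omega(\widetilde Q^{\{x\}},Q')/x$ is the same for all $n$ flips. Taking $\widetilde Q=Q^{\{x_l\}}$ gives (3) for $|S|=2$, and hence for all even $|S|$.

Fix $Q'$. By (3), the quotient of the two sides of (4) depends only on $B$. The right side is nonzero if $B\neq B'$, and also at $Q=Q'$, so this quotient is entire. The right side has order $R^{n(n-1)}$, so the quotient is bounded. It is therefore equal to its value $1$ at $Q=Q'$.

Finally $\Omega(A,A)=\Pi(A)\neq0$. So (4) gives the symmetry near $(A,A)$, and Lemma 2.5 extends it. $\square$

By continuity, the symmetry and (3)–(5) also hold for $Q'=A$. In the running example, $\Omega(Q,Q')=(B-B')/(4(E-E'))$.

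Exchanging particles with holes and left with right sends a state $y$ to a state $\hat y$. It also exchanges $\alpha$ with $\beta$, and entrances with exits. Let $\hat\psi$ be $\psi$ with $\alpha$ and $\beta$ exchanged. Note that $\kappa$, $E$ and $\Omega$ are unaffected.

**Proposition 4.3.** Let $Q$ be even and of generic level. Then
$$\psi_Q(\mathrm{full})=\frac{\Omega(A,Q)}{\Pi(A)}\frac{A(b)}{Q(b)} .\tag{6}$$
If $y$ has $k$ particles, then
$$\kappa^k\hat\psi_Q(\hat y)=\varphi(Q)\,\psi_Q(y),\qquad\text{where}\quad\varphi(Q)=\frac{\Omega(A,Q)}{\Pi(A)}\frac{A(a)}{Q(a)} .\tag{7}$$

*Proof.* Let $C=w^L(z+a)(z-b)$, an odd factor of level $0$. The polynomials $C,g_{1,L},\dots,g_{L,1}$ span the same space as $C,zC,\dots,z^{n-2}C$. The corresponding operators anticommute and have square zero. Also
$$\theta(C)1=\tfrac12\big(1+(-1)^LA(0)/Q(0)\big),$$
which vanishes on the factors reached from an odd one by $L$ flips. Thus $\theta(z^jC)\psi(\mathrm{full})=0$ on odd factors, for $j\le n-2$.

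As before, $\psi(\mathrm{full})$ obeys the rule (3), with $C$ in place of $Q'$ and $B'=0$. So does $\Omega(A,Q)/Q(b)$. Their quotient depends only on $B$. It is entire by (4), and bounded because $\binom{L+1}2+L+1=\binom n2$. Its value at $Q=A$ gives (6).

By Proposition 3.2 for the exchanged process, the left side of (7) is an eigenvector of $\mathcal L_\kappa$ with eigenvalue $E$. For $Q$ near $A$ this eigenvalue is simple, so the left side is a multiple of $\psi_Q$. The multiple is $\hat\psi_Q(\mathrm{full})$, as we see by taking $y=\varnothing$. We conclude by Lemma 2.5 and (6). $\square$

## 5. The joint law

The key step is to expand a truncated eigenfunction in eigenfunctions. All contours are positively oriented circles centred at $0$, consisting of generic levels.

**Proposition 5.1.** Let $Q'$ be $A$ or an even factor of generic level, and let $B'$ be its level. For every state $y$ and every $j\in\mathbb Z$,
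$$\oint_{|B|>|B'|}\big\langle\Omega(\cdot,Q')\,\kappa^j\psi(y)\big\rangle_B\,\frac{dB}{2\pi\mathrm i(B-B')}=\mathbf 1_{j\ge0}\;\kappa(Q')^j\,\psi_{Q'}(y).$$

*Proof.* By continuity we may take $B'$ generic. If $j\ge0$, the bracket is entire, and Proposition 4.2 gives its value at $B'$.

Let $j=-d<0$. The bracket is holomorphic for $B\ne0$, so it is enough to show that it tends to $0$ at infinity. Recall that $\Omega/\Pi$ is bounded. If $d\ge k$, where $k$ is the number of particles, the bracket is $O(R^{kL-d(L+1)})$ and we are done.

If $d<k$, use (1) to write
$$\kappa^{-d}\psi(y)=\pm\,\theta(g_{1-d,y_1})\cdots\theta(g_{k-d,y_k})\,\kappa^{-d}.$$
Since $y_i+i\ge k+1$, each $g_{i-d,y_i}$ is a polynomial, of degree at most $2n-2$. As $\kappa^{-d}\to0$, it remains to prove that for fixed polynomials $h_i$ of degree at most $2n-2$,
$$\big\langle\Omega(\cdot,Q')\,\theta(h_1)\cdots\theta(h_k)F\big\rangle_B=O(\max|F|).$$

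We use induction on $k$. By Euclidean division, we may suppose that each $h_i$ is a multiple of $Q'(-z)$ or has degree less than $n$. If all have degree less than $n$, the operators are bounded by Lemma 2.4(3). Otherwise, move an operator of the first kind to the left end. There it contributes $0$, by (5) and Lemma 2.3(4). The anticommutators met on the way do not depend on $B$, and they multiply shorter products. $\square$

**Theorem 5.2.** Let $0\le t_1\le\dots\le t_m$, $N_i\in\mathbb Z$ and $\varepsilon_i\in\{0,1\}$. Put $\omega_i=\varphi^{\varepsilon_i}\kappa^{-N_i}e^{t_iE}$. For every initial state $y$,
$$\mathbb P_y\big(J^{\varepsilon_i}_{t_i}\ge N_i\text{ for all }i\big)=\oint\!\cdots\!\oint\sum_{Q_1,\dots,Q_m}\psi_{Q_1}(y)\prod_{i=1}^m\frac{\omega_i(Q_i)}{\omega_i(Q_{i+1})}\,\frac{\Omega(Q_i,Q_{i+1})}{\Pi(Q_i)}\,\frac{dB_i}{2\pi\mathrm i(B_i-B_{i+1})}.$$
Here $|B_1|>\dots>|B_m|>B_{m+1}=0$, each $Q_i$ runs over the even factors of level $B_i$, and $Q_{m+1}=A$.

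*Proof.* By Proposition 3.2, $M_Q(t)=e^{-tE}\kappa^{J^0_t}\psi_Q(y(t))$ is a martingale, and $M_A=1$. By (7), the product $\omega_i(Q)M_Q(t_i)$ equals
$$\kappa^{J^0_{t_i}-N_i}\psi_Q(y(t_i))\quad\text{if }\varepsilon_i=0,\qquad \kappa^{J^1_{t_i}-N_i}\hat\psi_Q(\hat y(t_i))\quad\text{if }\varepsilon_i=1 .$$
So Proposition 5.1, for $\psi$ or for $\hat\psi$, gives
$$\mathbf 1\big(J^{\varepsilon_i}_{t_i}\ge N_i\big)\,M_{Q'}(t_i)=\oint\sum_{Q}\frac{\omega_i(Q)}{\omega_i(Q')}\frac{\Omega(Q,Q')}{\Pi(Q)}\,M_Q(t_i)\,\frac{dB}{2\pi\mathrm i(B-B')} .$$
Apply this with $i=m$ and $Q'=A$. Conditioning on the past at time $t_{m-1}$ replaces $M_Q(t_m)$ by $M_Q(t_{m-1})$. Continue with $i=m-1,\dots,1$, and end with $M_Q(0)=\psi_Q(y)$. Expectations and integrals can be exchanged because $J^0_t$ is dominated by a Poisson variable. $\square$

In the running example, $\Omega\,dB/(\Pi\,(B-B'))$ is the Cauchy kernel $dE/(E-E')$. We recover the renewal process of exits, whose increments have Laplace transform $1/\kappa$.

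The initial weight $\psi_{Q_1}(y)$ is $1$ for the empty state and is given by (6) for the full state. The stationary case is just as explicit.

**Proposition 5.3.** Let $\bar\psi(Q)$ be the stationary mean of $\psi_Q$. Let $\dot\kappa$ be the derivative of $\kappa(Q_B)$ at $B=0$. Then $\dot\kappa\ne0$, and
$$\bar\psi(Q)=\frac{\Omega(A,Q)}{\Pi(A)}\,\frac{\kappa(Q)-1}{\dot\kappa B}.\tag{8}$$

*Proof.* Near $A$ the eigenvalue is simple, so $\psi_Q$ is a holomorphic function of $\kappa$. By Remark 3.3, so are $Q$ and $B$. Hence $\dot\kappa\neq0$.

Subtract $\kappa(Q')$ times the case $j-1$ of Proposition 5.1 from the case $j$. Sum over $j\le0$ on a large circle, where $|\kappa|>1$, and take the stationary mean. This gives
$$\bar\psi(Q')=\oint\Big\langle\Omega(\cdot,Q')\,\big(\kappa-\kappa(Q')\big)\,\frac{\bar\psi}{\kappa-1}\Big\rangle_B\frac{dB}{2\pi\mathrm i(B-B')} .$$

The stationary mean of the eigenvalue equation reads $E\bar\psi=(\kappa-1)F$, with $F$ polynomial. So $\bar\psi/(\kappa-1)=F/E$ has a holomorphic expression near any even factor where $\kappa\ne1$ or $E\ne0$. If $\kappa=1$ and $E=0$, then $\psi_Q\equiv1$, and $Q=A$ by Remark 3.3.

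By Lemma 2.4(2), the only pole of the bracket is therefore at $B=0$, and it comes from the term $Q_B$. The bracket vanishes at $B'$ by Proposition 4.2. The residue at $0$ gives (8). $\square$

**Corollary 5.4.** From the empty state or the stationary distribution, the law of $(J^0_t)_{t\ge0}$ is symmetric in $\alpha$ and $\beta$. In the stationary regime, the entrance times and the exit times have the same law.

*Proof.* Theorem 5.2 with all $\varepsilon_i=0$, and with initial weight $1$ or (8), is symmetric. The second claim follows by exchanging particles and holes. $\square$

## 6. The scaling limit

Let $L\to\infty$ with $\frac12<\alpha,\beta\le1$, and suppose that
$$u_L=(2\alpha-1)\sqrt L\to u,\qquad v_L=(2\beta-1)\sqrt L\to v,\qquad u,v\in(0,\infty].$$
Fixed rates correspond to $u=v=\infty$. Let $T^\varepsilon_N$ be the first time at which $J^\varepsilon_t\ge N$. Thus $T^1_N$ and $T^0_N$ are the entrance and exit times of the $N$th particle.

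We first define the ingredients of the limit. Put
$$G(\xi)=e^{-\xi^2}\Big(1-\frac{\xi^2}{u^2}\Big)\Big(1-\frac{\xi^2}{v^2}\Big),\qquad D(\xi)=4-2\xi\,\frac{G'(\xi)}{G(\xi)} .$$
For $|r|<1$, let $X_r$ be the set of solutions of $G(\xi)=r\xi^2$ with $\operatorname{Re}\xi>0$, and let
$$\Lambda_r(\eta)=\log\Big(1+\frac{r\eta^2}{G(\mathrm i\eta)}\Big),\qquad \lambda_r(p)=\int_{\mathbb R}\Lambda_r(\eta)e^{\mathrm ip\eta}\frac{d\eta}{2\pi},\qquad \Phi_r(\xi)=\exp\int_0^\infty\lambda_r(p)e^{-p\xi}dp .$$
We set $\Phi_r(\infty)=1$.

Fix $0<\tau_1<\dots<\tau_m$, real numbers $s_i$, and $\varepsilon_i\in\{0,1\}$. For a finite set $S\subset X_r$ of even size, put
$$\varphi(r,S)=\Big(\frac{\Phi_r(v)}{\Phi_r(u)}\Big)^{1/2}(-r)^{|S|/2}\prod_{\xi\in S}\frac{\xi\,e^{\xi^2/2}}{(1-\xi/u)(1+\xi/v)},$$
$$\omega_i(r,S)=\varphi(r,S)^{\varepsilon_i}\exp\Big(\int_{\mathbb R}(s_i+\tau_i\eta^2)\Lambda_r(\eta)\frac{d\eta}{4\pi}+\sum_{\xi\in S}\Big(\frac{\tau_i\xi^3}3-s_i\xi\Big)\Big),$$
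where the square root equals $1$ at $r=0$. For the full and the stationary initial condition respectively, put
$$\nu(r,S)=\frac1{\Phi_r(v)}\prod_{\xi\in S}\frac{1+\xi/v}{1-\xi/v},\qquad\qquad \nu(r,S)=\frac{\lambda_r(0)-2\sum_{\xi\in S}\xi}{r\int_{\mathbb R}\eta^2G(\mathrm i\eta)^{-1}\frac{d\eta}{2\pi}} .$$
Finally, with $r_0=r_{m+1}=0$ and $S_0=S_{m+1}=\varnothing$, put
$$W_i=\Big[\Big(1-\frac{r_{i-1}}{r_i}\Big)\Big(1-\frac{r_{i+1}}{r_i}\Big)\Big]^{|S_i|/2}\prod_{\xi\in S_i}\frac{\Phi_{r_i}(\xi)^2}{\Phi_{r_{i-1}}(\xi)\Phi_{r_{i+1}}(\xi)D(\xi)}\prod_{\{\xi,\xi'\}\subset S_i}\Big(\frac{\xi-\xi'}{\xi+\xi'}\Big)^2\prod_{\substack{\xi\in S_i\\ \xi'\in S_{i+1}}}\frac{\xi+\xi'}{\xi-\xi'} .$$

**Theorem 6.1.** Start from the full state or from the stationary distribution, and let $N_i\sim\frac12\tau_iL^{3/2}$. The variables
$$\frac{T^{\varepsilon_i}_{N_i}-4N_i+2\varepsilon_iL}{2\sqrt L}\qquad(1\le i\le m)$$
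converge jointly in law. The limiting distribution function $\mathbf F(s_1,\dots,s_m)$ is
$$\oint\!\cdots\!\oint\exp\Big(\frac14\sum_{i=0}^m\int_0^\infty p\,(\lambda_{r_i}-\lambda_{r_{i+1}})^2dp\Big)\sum_{S_1,\dots,S_m}\nu(r_1,S_1)\prod_{i=1}^m\frac{\omega_i(r_i,S_i)}{\omega_i(r_{i+1},S_{i+1})}\,\frac{W_i\,dr_i}{2\pi\mathrm i(r_i-r_{i+1})} .$$
The circles $|r_1|>\dots>|r_m|>0$ are sufficiently small. Each $S_i$ runs over the finite subsets of $X_{r_i}$ of even size, and the sum converges absolutely.

The empty state is covered by exchanging particles and holes.

For the proof, we substitute $z=\xi/(2\sqrt L)$ and $B=4LA(0)^2r$. Then $P_B=A(0)^2(G_L(\xi)-r\xi^2)$, where
$$G_L(\xi)=(1-\xi^2/L)^L(1-\xi^2/u_L^2)(1-\xi^2/v_L^2).$$
An index $L$ marks the objects defined with $G_L$ instead of $G$. Since $G_L(\mathrm i\eta)\ge1+\eta^2$, no root is purely imaginary for $|r|<1$.

The function $D$ has finitely many zeros, and $G$ is nonzero at each of them. So the roots in $X_r$ are simple for small $r\ne0$. We fix circles in this range. By Hurwitz's theorem, the roots of $X^L_r$ in a bounded region converge to those of $X_r$. The next lemma controls the others. Put $f(x)=\log\frac{1+x}{1-x}-2x$.

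**Lemma 6.2.** There are $M,c>0$ such that, for large $L$, every $\xi\in X^L_{r_i}$ with $|\xi|\ge M$ satisfies:

1. $|1-\xi^2/u_L^2|$, $|1-\xi^2/v_L^2|$ and $|D_L(\xi)|$ are at least $c$;
2. $|\xi^2-\xi'^2|\ge c$ for every other root $\xi'$ of any of the $m$ levels;
3. $|\arg\xi|\le\pi/3$ and $L^{3/2}\operatorname{Re}f(\xi/\sqrt L)\le-c|\xi|^3$.

*Proof.* Let $\zeta=\xi^2$, and let $e$ be $u_L^2$ or $v_L^2$, so that $e\le L$. If $|\zeta-e|<|\zeta|/4$, then $|\zeta-e|<e/3$, and $|1-\zeta/L|^L\le\exp(-|\zeta|/2)$. For large $|\zeta|$ this contradicts $G_L=r\zeta$. Hence $\frac15\le|1-\zeta/e|=O(|\zeta|)$. The equation now gives
$$L\log|1-\zeta/L|=O(\log|\zeta|).\tag{9}$$
In particular $|\zeta|\le3L$ and $|1-\zeta/L|=1+o(1)$.

On the unit disc around $\zeta$, the derivative of $\log(G_L/\zeta)$ with respect to $\zeta$ is $-(1-\zeta/L)^{-1}+O(1/|\zeta|)$. It is therefore within $\frac14$ of a constant of modulus one. At $\zeta$ it equals $-D_L/(4\zeta)$, which completes (1). Between two roots, the logarithm changes by a value of $\log(r_j/r_i)$, which gives (2).

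Let $x=\xi/\sqrt L$. By (9), $x^2$ is within $O(L^{-1}\log|\xi|)$ of a point $x_0^2$ with $|1-x_0^2|=1$. We have $|\arg x_0|\le\pi/4$, which gives the bound on $\arg\xi$. With $p=\operatorname{Re}x_0$,
$$\Big|\frac{1+x_0}{1-x_0}\Big|=|1+x_0|^2\le1+2p+2p^2\le\exp(2p)-\tfrac43p^3 .$$
So $\operatorname{Re}f(x_0)\le-c|x_0|^3$. Since $df/d(x^2)=x/(1-x^2)$, replacing $x_0$ by $x$ changes $L^{3/2}\operatorname{Re}f$ by $O(|\xi|\log|\xi|)$. This proves (3). $\square$

*Proof of Theorem 6.1.* We apply Theorem 5.2 with $t_i=4N_i-2\varepsilon_iL+2s_i\sqrt L$, and with the initial weight (6) or (8). In this proof $Q_i$ denotes the factor whose $x_k$ correspond to $X^L_{r_i}$, and $Q_0=Q_{m+1}=A$. The factor $Q_i$ is even, by continuity from $r=0$. All even factors of its level are flips $Q_i^{S_i}$ with $|S_i|$ even.

*The term without flips.* Frullani's integral writes $\log(Q_i/A)$ as the Laplace transform of
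$$\frac1p\Big(Le^{-p\sqrt L}+e^{-pu_L}+e^{-pv_L}-\sum_{\xi\in X^L_{r_i}}e^{-p\xi}\Big).$$
The values of $\log(Q_i/A)$ at $\xi=\pm\mathrm i\eta$ add up to $\Lambda^L_{r_i}(\eta)$. By Fourier inversion, the displayed function is $\lambda^L_{r_i}(p)$, and $Q_i/A=\Phi^L_{r_i}$. Applying Frullani's integral to (4) gives
$$\frac{\Omega(Q_i,Q_{i+1})^4}{\Pi(Q_i)^2\,\Pi(Q_{i+1})^2}=\exp\int_0^\infty p\,(\lambda^L_{r_i}-\lambda^L_{r_{i+1}})^2dp .$$
So $\prod_{i=0}^m\Omega(Q_i,Q_{i+1})/\Pi(Q_i)$ is the first exponential in $\mathbf F$, with $\lambda^L$ for $\lambda$. The fourth root is fixed by the value $1$ at $r_1=\dots=r_m=0$.

For an unflipped factor we also have, using (4) for the first identity,
$$\varphi^2=\kappa^L\frac{\Phi^L_r(v_L)}{\Phi^L_r(u_L)},\qquad E=\frac{\lambda^L_r(0)}{4\sqrt L},\qquad 4E-\log\kappa=\int_{\mathbb R}\frac{\eta^2\Lambda^L_r(\eta)}{\sqrt L\,(L+\eta^2)}\frac{d\eta}{2\pi}.$$
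For $L\ge4$, the function $\Lambda^L_r$ and its derivative are uniformly $O((1+|\eta|)^{-5})$, and they converge pointwise. Hence $\lambda^L_r\to\lambda_r$ in $L^2((1+p^2)dp)$, and so in $L^1$. Thus the exponential converges, and $\omega_i$ tends to $\omega_i(r,\varnothing)$. Moreover $\log\Phi^L_r$ converges uniformly and boundedly on the right half-plane.

*The effect of flips.* For even $|S|$, the definition of $\Pi$ gives
$$\frac{\Pi(Q)}{\Pi(Q^S)}=\prod_{\{x,x'\}\subset S}\Big(\frac{x-x'}{x+x'}\Big)^2\prod_{x\in S}\frac{Q(x)^2}{2xP_B'(x)},\qquad\text{and}\qquad\frac{2P_B'(x)}{x}=-B\,D_L(\xi).$$
Apply (3) to both arguments of each $\Omega$. Together with these identities, it shows that the flips multiply $\prod_{i=0}^m\Omega/\Pi$ by exactly $\prod_{i=1}^mW^L_i$.

They multiply $\omega_i$ by
$$(-r)^{\varepsilon_i|S|/2}\prod_{\xi\in S}e^{N_if(\xi/\sqrt L)-s_i\xi}\left(\frac{\xi\,e^{\sqrt L\xi}\,(1+\xi/\sqrt L)^{-L}}{(1-\xi/u_L)(1+\xi/v_L)}\right)^{\varepsilon_i},$$
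which tends to $\omega_i(r,S)/\omega_i(r,\varnothing)$.

Each flip multiplies $Q(b)$ by $(v_L-\xi)/(v_L+\xi)$, and $\kappa$ by $(\sqrt L-\xi)/(\sqrt L+\xi)$. So the last fraction in (6) or (8) tends to $\nu(r_1,S_1)$. In (8) it is uniformly $O(1+\sum_{S_1}|\xi|)$. We have shown that the sum converges term by term.

*Domination.* A large root $\xi\in S_i$ carries the factor $e^{(N_i-N_{i-1})f(\xi/\sqrt L)}$, where $N_0=0$. By Lemma 6.2(1), its other individual factors are $e^{O(|\xi|^2)}$. So its weight is $O(e^{-c|\xi|^3})$ by Lemma 6.2(3). The number of roots in a disc grows at most polynomially with the radius, by Lemma 6.2(2).

The factors involving two roots form, up to sign, the product over $0\le i\le m$ of Schur's Pfaffians
$$\prod_{k<l}\frac{z_k-z_l}{z_k+z_l}=\operatorname{Pf}\Big(\frac{z_k-z_l}{z_k+z_l}\Big),\qquad\{z_k\}=S_i\cup(-S_{i+1}).$$
Their entries are $O\big((1+|z_k|)^2(1+|z_l|)^2\big)$. Let $\sigma=\sum|S_i|$. By Hadamard's inequality, the product is at most $C^\sigma\sigma^{\sigma/2}\prod(1+|\xi|)^4$.

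The terms with a given $\sigma\ge1$ therefore have total modulus at most $C_1^\sigma\sigma^{\sigma/2}/\sigma!$. The same bound shows that the terms containing a root outside a large disc have a small sum. All this is uniform in $L$ and on the circles. Hence the probabilities converge to $\mathbf F$. It remains to prove that each of the $m$ variables is tight.

*The upper tail.* Take $m=1$, let $s\to+\infty$, and use the circle $|r|=1/s$. The term $S=\varnothing$ is holomorphic in $r$ and contributes $1$. Since $\Lambda_r=O(1/s)$, the factors that do not involve roots are bounded.

A fixed large disc contains at most two roots, which tend to $u$ or $v$. Outside it, the argument of Lemma 6.2 shows that the $\xi^2$ are separated, and the equation gives $\operatorname{Re}\xi^2=\log s+O(\log|\xi|)$. Put $p=\operatorname{Re}\xi\ge|\xi|/2$, so that $\operatorname{Re}\xi^3=p\,(3\operatorname{Re}\xi^2-2p^2)$. It follows that every root has weight at most $s^Ce^{-cs-c|\xi|^3}$. The previous bound now gives $\mathbf F(s)\to1$.

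*The lower tail.* By monotonicity the times are smallest for the full state, so we consider only this case. Exchange particles and holes, and use the strip of Section 1.2. Then $T^\varepsilon_N$ is the largest weight of a directed path in the strip from $(1,1)$ to $(N-\varepsilon L,N)$. The cells carry independent exponential weights of mean at least $1$.

We use the following result [3, Theorems 4.1 and 4.2(iii)], for weights of mean $1$. Let $U$ be the rectangle of width $2\rho^{2/3}$ around the segment from $(0,0)$ to $(\rho,\rho)$. Take a point in its first third and a point in its last third, at $\ell^1$ distance $d$. With probability at least $1-Ce^{-cx}$, they are joined by a path in $U$ of weight at least $2d-(x+C)\rho^{1/3}$.

Cut the segment between our two endpoints into $K$ equal pieces, with $K$ large and fixed. Each piece has length of order $\rho=N/K$ and moves across the strip by $O(L/K)$, while $\rho^{2/3}\asymp K^{-2/3}L$. So each piece joins the two ends of such a rectangle contained in the strip. Concatenating the paths gives $T^\varepsilon_N\ge4N-2\varepsilon L-x\sqrt L$, with a probability that tends to $1$ as $x\to\infty$, uniformly in large $L$. $\square$

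## 7. Open problems

Our results are limited to $q=0$. For $q>0$ the Bethe equations no longer reduce to a single polynomial, and we do not know what replaces $\Omega$.

We have only treated the two boundaries. The currents through interior bonds would require an analogue of Proposition 5.1 for each bond. Also, Theorem 5.2 applies throughout the phase diagram, but we have not carried out the limit for $u\le0$ or $v\le0$.

Finally, Corollary 5.4 is a statement about fillings of a strip. A bijective proof would be welcome, perhaps by growth diagrams like those that relate stammering tableaux to rook placements in [12].
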